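\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\epsilon}

\title{\bf On the KAM threshold of the Fermi--Pasta--Ulam chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a KAM theorem whose smallness condition is polynomial in the number of degrees of freedom, and in which all degrees of freedom may interact with each other. We deduce that, for all large $N$ outside a set of density zero, invariant tori fill most of the phase space of the Fermi--Pasta--Ulam chain with $N$ particles as soon as the energy is below a fixed negative power of $N$.
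\end{abstract}

\section{Introduction and main results}

The persistence of regular motions in systems with very many degrees of freedom is a basic question of statistical mechanics. Its modern history begins with the experiment of Fermi, Pasta and Ulam \cite{FPU} on the chain
\begin{equation}\label{fpu}
H=\sum_{j=1}^N\frac{p_j^2}2+\sum_{j=0}^NW(q_{j+1}-q_j),\qquad q_0=q_{N+1}=0,
\end{equation}
where $W(r)=\frac12r^2+\frac\alpha3r^3+\frac\beta4r^4+O(r^5)$ is real analytic near $0$. They expected the energy to spread among the normal modes, and it did not.

Izrailev and Chirikov \cite{IC} explained this by a threshold: below a certain energy most motions should lie on KAM tori. For fixed $N$ this is now a theorem. Nishida \cite{Ni} obtained it for $\alpha=0$ under a non-resonance assumption, Rink \cite{Ri} removed the assumption, and Henrici and Kappeler \cite{HK} included the cubic term. These results do not say how the threshold depends on $N$. Resonance overlap arguments and simulations suggest a power of $N$, see \cite{IC,Sh,CCPC}, whereas the classical KAM estimates involve inverse powers of $N!$, see \cite{Wa}. Results with a good dependence on $N$, such as \cite{BM,GMMP}, concern finite times.

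A polynomial threshold was proved by Wayne \cite{Wa} for chains of rotators with short range interactions, and spatial structure was further exploited in \cite{FSW,Po90}. This does not apply to \eqref{fpu}, because there the angles belong to the normal modes, and each mode interacts with all the others. Long range interactions are allowed in several constructions of infinite dimensional tori \cite{Bo,Co,CGP,CDZZ,DFP}, where amplitudes or couplings decay with the index; see also \cite{TL} for recent work on Kuksin's problem of polynomially decaying actions. In the chain, typical data give comparable energies to all modes. To our knowledge, no polynomial threshold was known either for \eqref{fpu} or for general long range systems. The purpose of this paper is to provide one in both cases.

We first fix some notation. For $k\in\Z^n$ we write $|k|=\sum_j|k_j|$. The symbol $|\cdot|_\infty$ denotes the maximum norm on $\C^n$ and the induced norm on matrices. Cubes are closed and parallel to the axes. For a cube $B\subset\R^n$, $B_r$ is its open complex $r$-neighbourhood in the maximum norm, and $\T=\R/2\pi\Z$.

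\begin{definition}
A \emph{KAM torus} is a real analytic invariant Lagrangian torus on which the flow is analytically conjugate to a linear flow with rationally independent frequencies.
\end{definition}

Set $M=N+1$. The normal modes of \eqref{fpu}, their frequencies and their energies are given, for $a=1,\dots,N$, by
\[
(\hat q_a,\hat p_a)=\sqrt{\frac2M}\sum_{j=1}^N(q_j,p_j)\sin\frac{\pi aj}M,\qquad
\omega_a=2\sin\frac{\pi a}{2M},\qquad E_a=\frac{\hat p_a^2+\omega_a^2\hat q_a^2}2 .
\]
We also set
\[
\Delta_N=\min\{|k\cdot\omega|\,:\,k\in\Z^N,\ |k|\le4,\ k\cdot\omega\ne0\}.
\]
Our first result is proved in Section \ref{chain}.

\begin{theorem}\label{thmfpu}
There exist a constant $C_*$, a set $\mathcal N\subset\N$ of natural density one and a Lebesgue null set $\mathcal X\subset\R\setminus\{0,\frac23\}$ with the following property. Assume that either $\alpha=0\neq\beta$, or $\alpha\ne0$ and $\beta/\alpha^2\notin\mathcal X$. Let $N\in\mathcal N$ be larger than a constant depending on $W$, and let
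\[
0<E\le N^{-C_*}.
\]
Let $\mathcal D\subset[0,E]^N$ be a compact convex set containing a cube of side $E^{41/40}$. Then the region $\{(E_1,\dots,E_N)\in\mathcal D\}$ of the phase space is filled by KAM tori of \eqref{fpu}, up to a set of relative Liouville measure at most $E^{1/300}$. On these tori each $E_a$ oscillates by at most $E^{7/6}$.

For large $N\notin\mathcal N$ the same holds if $0<E\le(\Delta_N/N)^{C_*}$.
\end{theorem}

\begin{remark}
The theorem covers the $\alpha$-model ($\beta=0$), the $\beta$-model ($\alpha=0$) and the potentials tangent to the Toda potential ($\beta=\frac23\alpha^2$). Taking for $\mathcal D$ the simplex $\sum E_a\le E$, we see that most motions of low energy are quasi-periodic. Taking a small cube with vertex $(E/2,0,\dots,0)$, we see that most small perturbations of a datum with one excited mode never reach equipartition.
\end{remark}

The difficulty lies in the small divisors, and it is best seen on the Bryuno sum \cite{Br}. Let $\omega\in[-2,2]^n$, with $n$ large, and let $\Omega(L)=\min_{0<|k|\le L}|k\cdot\omega|$. For $4\le L\le\sqrt n$ there are at least $n^{L/2}$ ways of summing $L$ distinct components of $\omega$, and all the sums lie in an interval of length $4L$. Hence $\Omega(2L)\le n^{-L/4}$, and
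\begin{equation}\label{bryuno}
\sum_{8\le 2^m\le\sqrt n}\frac1{2^m}\log\frac1{\Omega(2^m)}\ge c\,(\log n)^2
\end{equation}
for \emph{every} such $\omega$, with $c>0$ absolute. The Bryuno sum measures the width of analyticity consumed by a scheme which shrinks the strip uniformly. Near an equilibrium, a strip of width $\sigma$ is available only at amplitudes of order $e^{-\sigma}$. So one expects at best a threshold $n^{-c\log n}$ from such a scheme.

We get around \eqref{bryuno} with an idea of Argentieri and Corsi \cite{AC}. They observed that the divisor $k\cdot\omega$ costs analyticity only in the directions close to $k$. They then constructed non-Bryuno vectors in the plane whose resonant directions turn from one scale to the next, so that the losses do not add up. We show that in high dimension the losses fail to add up for most values of the actions, with no construction needed. The domains that arise have a complicated shape, and we describe them by the following objects.

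\begin{definition}\label{weight}
A \emph{weight} is a function $w:\Z^n\to[0,\infty)$ such that $w(0)=0$, $w(-k)=w(k)$ and $w(k+l)\le w(k)+w(l)$. Its \emph{partition function} is
\[
Z(w)=\sum_{k\in\Z^n}e^{-w(k)/20}\in[1,\infty].
\]
\end{definition}

The model is the support function of a symmetric convex set $\mathcal C\subset\R^n$. In that case $e^{w(k)}$ is the supremum of $|e^{ik\cdot\theta}|$ over $\operatorname{Im}\theta\in\mathcal C$, which is the type of norm used in \cite{AC}. Our second result is the following.

\begin{theorem}\label{thmkam}
There is an absolute constant $C_0$ with the following property. Let $n\ge2$ and $K\ge1$, let $Q\subset\R^n$ be a cube of side $1$, and let $w$ be a weight with $Z(w)<\infty$. Consider a real Hamiltonian
\[
H(\theta,I)=h(I)+\sum_{k\in\Z^n}f_k(I)e^{ik\cdot\theta},
\]
with $h$ and the $f_k$ holomorphic on $Q_1$. Assume that $|\partial^2h|_\infty\le K$ on $Q_1$, that $|(\partial^2h)^{-1}|_\infty\le K$ on $Q$, and that for some $\e>0$
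\[
\sum_{k\in\Z^n}e^{w(k)+2|k|}\sup_{Q_1}|f_k|\le\e .
\]
Then $\T^n\times Q$ contains a compact union of KAM tori whose complement has relative measure at most
\[
C_0\,nK^2Z(w)\,\e^{1/32}.
\]
These tori are graphs over $\T^n$, and on them each action oscillates by at most $\e^{1/2}$.
\end{theorem}

We shall apply it with $w(k)=20|k|\log n$, for which
\begin{equation}\label{w0}
Z(w)=\Big(\frac{n+1}{n-1}\Big)^n\le9,\qquad e^{w(k)+2|k|}\le n^{23|k|}.
\end{equation}
Thus a strip of width $O(\log n)$ is enough, in spite of \eqref{bryuno}. We close with a few comments.

\medskip\noindent{\bf Rotators with long range interactions.}
Take $H=\frac12\sum I_j^2+\varepsilon\sum_{i<j}J_{ij}\cos(\theta_i-\theta_j)$ with arbitrary $|J_{ij}|\le1$. For every $n$, the tori fill any $\T^n\times Q$ up to a fraction $9C_0(n^{80}|\varepsilon|)^{1/32}$. The same argument gives a polynomial threshold for all trigonometric potentials of bounded degree with bounded coefficients. In this class some power of $n$ is unavoidable. Indeed, for $n$ uncoupled pendula $\frac12I_j^2+\varepsilon\cos\theta_j$ with $\varepsilon>0$ small, invariant graphs fill at most a fraction $(1-c\sqrt\varepsilon)^n$ of $\T^n\times[-\frac12,\frac12]^n$.

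\medskip\noindent{\bf What is not proved.}
The exponent $C_*$ is large and we have not optimized it. We say nothing on the thermodynamic limit, where $E$ is proportional to $N$. The null set $\mathcal X$ comes from the twist condition. The set $\mathcal N$ enters only through a bound $\Delta_N\ge N^{-\lambda}$. Such a bound would hold for all large $N$ if nonzero sums of at most eight roots of unity were always bounded below by a negative power of their common order. This is an open problem going back to Myerson \cite{My}.

\medskip\noindent{\bf Related methods.}
The nested action domains of Section \ref{kam} follow Arnold \cite{Ar}, and the estimates in Fourier norms follow P\"oschel \cite{Po93}. Removing only the harmonics far from resonance, and letting a change of norm reduce the others, is a feature of renormalization schemes \cite{Ko,BGK}. Averaging a small power of the exponential weights recalls the fractional moment method \cite{AM}. The new point is Lemma \ref{cut}, together with its use in Proposition \ref{step}: the single number $Z(w)$ controls all the directional losses.

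\medskip

In Section \ref{class} we deduce from Theorem \ref{thmkam} a criterion for elliptic equilibria. In Section \ref{chain} we verify it for the chain. Theorem \ref{thmkam} is proved in Section \ref{kam}, which does not depend on the results of the previous two. The set $\mathcal N$ is constructed in Appendix \ref{app}.

\section{A class of elliptic equilibria with a polynomial threshold}\label{class}

We write $z_j=\sqrt{I_j}\,e^{i\theta_j}$ and
\[
\{F,G\}=\partial_\theta F\cdot\partial_IG-\partial_IF\cdot\partial_\theta G=i(\partial_zF\cdot\partial_{\bar z}G-\partial_{\bar z}F\cdot\partial_zG),\qquad \ad_\chi G=\{G,\chi\}.
\]
If $\Phi$ is the time-one map of $\chi$ and $\{H_0,\chi\}=-F$, the Lie series reads
\begin{equation}\label{lie}
(H_0+P)\circ\Phi=H_0+P-F+\sum_{j\ge1}\frac1{j!}\ad_\chi^j\Big(P-\frac F{j+1}\Big).
\end{equation}
In our applications $F$ consists of some of the terms of $P$, so that the norm of $P-F/(j+1)$ does not exceed that of $P$.

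Consider a real Hamiltonian $H=H_2+H_3+\cdots$, where $H_2=\omega\cdot I$ and $H_p$ is homogeneous of degree $p$ in $(z,\bar z)$. A monomial $z^a\bar z^b$ is \emph{resonant} if $(a-b)\cdot\omega=0$. We denote by $[G]$ the sum of the moduli of the coefficients of a polynomial $G$.

\begin{proposition}\label{criterion}
There is an absolute constant $C_1$ with the following property. Let $\Lambda\ge n\ge2$ and assume that:
\begin{enumerate}
\item $[H_p]\le\Lambda^p$ for all $p\ge3$;
\item if $|k|\le4$, then either $k\cdot\omega=0$ or $|k\cdot\omega|\ge1/\Lambda$;
\item $H_3$ has no resonant monomial and, if $\chi_3$ is the solution of $\{H_2,\chi_3\}=-H_3$ without resonant monomials, the resonant part of
\[
\tilde H_4=H_4+\tfrac12\{H_3,\chi_3\}
\]
is a quadratic form $\frac12AI\cdot I$ in the actions, with $A$ symmetric;
\item $|A^{-1}|_\infty\le\Lambda$.
\end{enumerate}
Let $0<\mu\le\Lambda^{-C_1}$, and let $\mathcal D\subset[0,\mu]^n$ be a compact convex set containing a cube of side $\mu^{21/20}$. Then KAM tori fill the region $\{I\in\mathcal D\}$ up to a set of relative measure at most $\mu^{1/200}$. On them each $I_j$ oscillates by at most $\mu^{6/5}$.
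\end{proposition}

Below, $\Lambda^{O(1)}$ denotes a power of $\Lambda$ with an absolute exponent. For a power series with homogeneous parts $G_p$ we set $\|G\|_r=\sum_p[G_p]r^p$. We start with a quantitative Birkhoff normal form.

\begin{lemma}\label{birk}
Assume conditions 1--3. There is a real symplectic map $\Gamma$, injective on a polydisc of radius $r_*=\Lambda^{-O(1)}$, such that $H\circ\Gamma=H_2+\frac12AI\cdot I+\mathcal R$ and, for $r\le r_*$,
\[
|A|_\infty\le\Lambda^{O(1)},\qquad\|\mathcal R\|_r\le\Lambda^{O(1)}r^5,\qquad\|z_j\circ\Gamma-z_j\|_r\le\Lambda^{O(1)}r^2.
\]
\end{lemma}

\begin{proof}
If $F,G$ are homogeneous of degrees $p,q$, then $[\{F,G\}]\le pq[F][G]$. Hence $[\chi_3]\le\Lambda^4$ and $[\tilde H_4]\le5\Lambda^7$, and the latter gives the bound on $A$. Let $\chi_4$ be the polynomial without resonant monomials such that $-\{H_2,\chi_4\}$ is the non-resonant part of $\tilde H_4$. Then $[\chi_4]\le5\Lambda^8$.

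For $\chi\in\{\chi_3,\chi_4\}$ and $G$ homogeneous of degree $p$ we have
\[
\frac{[\ad_\chi^jG]}{j!}\le[G]\,(4[\chi])^j\,\frac{p(p+2)\cdots(p+2j-2)}{j!}\le2^p[G]\,(16[\chi])^j .
\]
Put $r_0=\Lambda^{-4}/64$. It follows that $\|\ad_\chi^jG\|_r/j!\le2^{-j}\|G\|_{2r}$ for every series $G$ and every $r\le r_0$.

Let $\Phi_3,\Phi_4$ be the time-one maps of $\chi_3,\chi_4$, and let $\Gamma=\Phi_3\circ\Phi_4$. Since $\|H-H_2\|_{2r_0}\le\frac12$, two applications of \eqref{lie} give $\|H\circ\Gamma-H_2\|_{r_0/2}\le2$. They also show that the terms of degree at most four in $H\circ\Gamma$ are $H_2+\frac12AI\cdot I$. In the same way $\|z_j\circ\Gamma\|_{r_0/2}\le8r_0$. Since $\mathcal R$ starts at degree five and $z_j\circ\Gamma-z_j$ at degree two, the estimates follow by homogeneity. Finally, $\Gamma$ is injective because it is a composition of flows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
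Put $s=\mu^{11/10}$ and $\eta=6\mu^{1/20}$. Let $c$ be the centre of the cube of side $\mu^{21/20}$ contained in $\mathcal D$, and let $\mathcal D'=c+(1-\eta)(\mathcal D-c)$. Then $|\mathcal D'|\ge(1-n\eta)|\mathcal D|$ and, by convexity, $\mathcal D'+[-3s,3s]^n\subset\mathcal D$.

Consider the cubes $B$ of the grid $s\Z^n$ that meet $\mathcal D'$. Each of them satisfies $B+[-2s,2s]^n\subset\mathcal D$. Hence $\operatorname{Re}I_j>0$ and $|I_j|\le2\mu$ on $B_s$, and the functions $\sqrt{I_j}$ are holomorphic there.

On $\T^n\times B$ we set $I=sJ$ and divide $H\circ\Gamma$ by $s^2$. This changes the flow only by a constant rescaling of time. We obtain a Hamiltonian as in Theorem \ref{thmkam}, with
\[
h(J)=s^{-1}\omega\cdot J+\tfrac12AJ\cdot J,\qquad K\le\Lambda^{O(1)},
\]
and with perturbation $s^{-2}\mathcal R$. We use the weight in \eqref{w0}. A monomial of degree $p$ contributes to a harmonic with $|k|\le p$. So the norm of the perturbation is at most
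\[
s^{-2}\|\mathcal R\|_{n^{23}\sqrt{2\mu}}\le\Lambda^{O(1)}\mu^{3/10}\le\mu^{1/4}=:\e,
\]
if $C_1$ is large. Therefore KAM tori of $H\circ\Gamma$ fill $\T^n\times B$ up to a fraction $\Lambda^{O(1)}\mu^{1/128}$.

The map $\Gamma$ preserves volume and moves the actions by at most $\Lambda^{O(1)}\mu^{3/2}<s$. It therefore sends these tori into $\{I\in\mathcal D\}$. The fraction of this region left uncovered is at most $n\eta+\Lambda^{O(1)}\mu^{1/128}\le\mu^{1/200}$. The actions oscillate by at most $s\mu^{1/8}+\Lambda^{O(1)}\mu^{3/2}\le\mu^{6/5}$.
\end{proof}

\section{The normal form of the chain}\label{chain}

We now check the conditions of Proposition \ref{criterion} for \eqref{fpu}, with $n=N$. Set
\[
u_a=\frac{\pi a}{2M},\qquad x_a=\omega_a\hat q_a,\qquad z_a=\frac{x_a-i\hat p_a}{\sqrt{2\omega_a}},
\]
so that $E_a=\omega_aI_a$ and $x_a=\sqrt{2E_a}\cos\theta_a$. For $j=0,\dots,N$ one has
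\begin{equation}\label{rj}
r_j:=q_{j+1}-q_j=\sum_{a=1}^Nx_a\phi_a(j),\qquad\phi_a(j)=\sqrt{\frac2M}\cos(at_j),\qquad t_j=\frac{\pi(j+\frac12)}M .
\end{equation}
The sum $\sum_{j=0}^N\cos(mt_j)$ equals $(-1)^{m/2M}M$ if $2M$ divides $m$, and vanishes otherwise. In particular the $\phi_a$ are orthonormal, and orthogonal to the constants.

We use the following published result.

\begin{theorem}[\cite{HK}; see also \cite{Ri}]\label{hk}
For $N\ge3$ and all $\alpha,\beta$, the Hamiltonian \eqref{fpu} has a Birkhoff normal form of order four. That is, a local symplectic change of coordinates turns it into the sum of $H_2$, a quadratic form in the actions, and terms of order at least five.
\end{theorem}

The quadratic form is also computed in \cite{HK}. We derive it again, in the notation we need. Let $\one=(1,\dots,1)^T$, let $S$ be the matrix exchanging the coordinates $a$ and $M-a$, and let $\Pi$ be the projection on the coordinate $M/2$, with $\Pi=0$ if $M$ is odd. Define
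\[
D=\operatorname{diag}(\sin^{-2}u_a),\qquad G=4\,\one\one^T-\Id-2S+\Pi,\qquad T=2\alpha^2D+(3\beta-2\alpha^2)G,
\]
and write $\mathsf E=(E_1,\dots,E_N)$.

\begin{lemma}\label{nf}
Condition 3 of Proposition \ref{criterion} holds, and $\frac12AI\cdot I=\frac1{16M}\,T\mathsf E\cdot\mathsf E$.
\end{lemma}

\begin{proof}
The product $x_ax_bx_c$ appears in $H_3=\frac\alpha3\sum r_j^3$ only if one index is the sum of the other two, or if $a+b+c=2M$. In both cases $\omega_a,\omega_b,\omega_c$ are twice the sines of the angles of a non-degenerate triangle. By the law of sines and the triangle inequality, $\pm\omega_a\pm\omega_b\pm\omega_c\ne0$. So $H_3$ has no resonant monomial.

Since moreover the $\omega_a$ are distinct, the resonant terms of degree four do not depend on the normalizing transformation, up to a rotation of the angles. By Theorem \ref{hk}, the resonant part of $\tilde H_4$ is therefore its average $\langle\tilde H_4\rangle$ over the angles. It remains to compute this average.

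For $H_4=\frac\beta4\sum r_j^4$ we use
\[
\langle r_j^4\rangle=3\Big(\sum_aE_a\phi_a(j)^2\Big)^2-\frac32\sum_aE_a^2\phi_a(j)^4,\qquad
\sum_j\phi_a^2\phi_b^2=\frac{2+\delta_{a,b}-\delta_{a+b,M}}{2M},
\]
which give $\langle H_4\rangle=\frac{3\beta}{16M}G\mathsf E\cdot\mathsf E$.

Next, $\{H_3,\chi_3\}=\sum_cF_cX_c$, where
\[
F_c=\frac{\partial H_3}{\partial x_c}=\alpha\sum_jr_j^2\phi_c(j),\qquad X_c=\{x_c,\chi_3\}.
\]
Let $\mathcal L=\{\cdot,H_2\}$. From $\mathcal L\chi_3=H_3$ and the Jacobi identity we get $\mathcal LX_c=\omega_c\{\hat p_c,\chi_3\}$, and then $(\mathcal L^2+\omega_c^2)X_c=-\omega_c^2F_c$. Hence
\begin{equation}\label{second}
\frac12\langle\{H_3,\chi_3\}\rangle=-\frac12\sum_c\sum_k\frac{\omega_c^2}{\omega_c^2-(k\cdot\omega)^2}\,|\hat F_c(k)|^2,
\end{equation}
where $k$ runs over the harmonics present in $F_c$. These are read off from
\[
r_j^2=\frac1M\sum_{a,b}x_ax_b\big(\cos((a+b)t_j)+\cos((a-b)t_j)\big),
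\]
together with $\cos((2M-c)t_j)=-\cos(ct_j)$ and $\cos(Mt_j)=0$. There are three kinds.

\smallskip\noindent\emph{The harmonics $\theta_a\pm\theta_b$, with $a<b$.}
The product $x_ax_b$ appears, with coefficient $\pm\alpha\sqrt{2/M}$, in the two $F_c$ for which $\omega_c^2=4\sin^2(u_a\pm u_b)$. The one with the plus sign is absent if $a+b=M$. Each of the two harmonics of $x_ax_b$ has mean square $E_aE_b/2$. The sum-to-product formulas give
\[
\sum_\pm\frac{\sin^2(u+v)}{\sin^2(u+v)-(\sin u\pm\sin v)^2}=-\frac{\cos(u+v)}{\sin u\sin v}.
\]
For $(u,v)=(u_a,u_b)$ this vanishes when $a+b=M$. Its values at $(u_a,u_b)$ and at $(u_a,-u_b)$ add up to $2$. So the contribution to \eqref{second} is $-\frac{\alpha^2}ME_aE_b$.

\smallskip\noindent\emph{The harmonics $2\theta_a$.}
If $2a\ne M$, then $x_a^2=E_a(1+\cos2\theta_a)$ appears, with coefficient $\pm\alpha/\sqrt{2M}$, in the $F_c$ for which $\omega_c^2=4\sin^22u_a$. The contribution is $\frac{\alpha^2}{8M}E_a^2\cot^2u_a$. If $2a=M$ there is none.

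\smallskip\noindent\emph{The constant terms.}
For $2a<M$ one has $\langle F_{2a}\rangle=\alpha(E_a-E_{M-a})/\sqrt{2M}$, and the other averages vanish. The contribution is $-\frac{\alpha^2}{4M}(E_a-E_{M-a})^2$.

\smallskip
Adding up, \eqref{second} equals $\frac{\alpha^2}{8M}(D-G)\mathsf E\cdot\mathsf E$, and the formula follows.
\end{proof}

\begin{lemma}\label{twist}
There is a null set $\mathcal X\subset\R\setminus\{0,\frac23\}$ such that, for $(\alpha,\beta)$ as in Theorem \ref{thmfpu} and $N$ large, the Euclidean norm of $T^{-1}$ is at most $C(\alpha,\beta)N^3$.
\end{lemma}

\begin{proof}
If $\beta=\frac23\alpha^2\ne0$, then $T=2\alpha^2D$ and $D\ge\Id$.

Suppose $\alpha\beta=0$. Then $T$ is a nonzero multiple of $Y-4\,\one\one^T$, where $Y=\Id+2S-\Pi$ if $\alpha=0$, and $Y=\Id+2S-\Pi+D$ if $\beta=0$. In the first case the eigenvalues of $Y$ lie in $\{-1,2,3\}$, and $\one^TY^{-1}\one\ge N/3$.

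In the second case, for $2a<M$, the block of $Y$ with indices $a,M-a$ has off-diagonal entries $2$, trace $y+2$ and determinant $2y-3$, where $y=(\sin u_a\cos u_a)^{-2}\ge4$. Its eigenvalues are at least $5/6$, and the entries of its inverse add up to $(y-2)/(2y-3)\ge2/5$. If $M$ is even there is also a $1\times1$ block, equal to $4$.

So in both cases $\|Y^{-1}\|\le2$ and $\one^TY^{-1}\one\ge N/5$. The identity
\[
(Y-4\,\one\one^T)^{-1}=Y^{-1}+\frac{4\,Y^{-1}\one\one^TY^{-1}}{1-4\,\one^TY^{-1}\one}
\]
shows that $T^{-1}$ is bounded uniformly in $N$.

In the remaining cases $T$ is a nonzero multiple of $\kappa D+G$, with $\kappa=2/(3\beta/\alpha^2-2)$. Since $D\ge\Id$, each ordered eigenvalue of $\kappa D+G$ increases with $\kappa$, with slope at least $1$. So the values of $\kappa$ for which some eigenvalue lies in $[-N^{-3},N^{-3}]$ form a set of measure at most $2N^{-2}$. The Borel--Cantelli lemma concludes the proof.
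\end{proof}

\begin{proof}[Proof of Theorem \ref{thmfpu}]
Take $\Lambda=M^8/\Delta_N$, with $N$ large depending on $W$. Note that $\Delta_N\le\omega_1\le1$.

By \eqref{rj} we have $[r_j]\le3\sqrt M$. Hence $[H_p]\le M(C_W\sqrt M)^p\le M^p$ for $p\ge3$, which is condition 1. Condition 2 holds by the definition of $\Delta_N$, and condition 3 by Lemma \ref{nf}. Since $A=\frac1{8M}\operatorname{diag}(\omega)\,T\operatorname{diag}(\omega)$ and $\omega_a\ge2/M$, Lemma \ref{twist} gives $|A^{-1}|_\infty\le C_WM^{13/2}$. So condition 4 holds too.

Let $E\le(\Delta_N/N)^C$, with $C$ a large absolute constant, and put $\mu=ME$. Then $\mu\le\Lambda^{-C_1}$. In the variables $I_a=E_a/\omega_a$, the set $\mathcal D$ becomes a convex subset of $[0,\mu]^N$ containing a cube of side $\frac12E^{41/40}\ge\mu^{21/20}$. Proposition \ref{criterion} applies, and it gives the conclusion because $\mu^{1/200}\le E^{1/300}$ and $2\mu^{6/5}\le E^{7/6}$.

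Finally, $\omega_a=2\cos\frac{\pi(M-a)}{2M}$ is a sum of two $4M$-th roots of unity. So $k\cdot\omega$ is a sum of at most eight of them when $|k|\le4$. By Proposition \ref{roots} there is $\lambda$ such that $\Delta_N\ge N^{-\lambda}$ for all $N$ in a set $\mathcal N$ of density one. It suffices to take $C_*=C(1+\lambda)$.
\end{proof}

\section{The KAM scheme}\label{kam}

At each step we divide the action domain into small cubes, and each cube gets its own weight. The harmonics which are not resonant on the cube are removed by a change of variables. The resonant ones are made small by lowering the weight in their directions only. The next lemma measures the cost of this operation.

\begin{lemma}\label{cut}
Let $w$ be a weight with $Z(w)<\infty$, let $R=-R\subset\Z^n\setminus\{0\}$ and let $d>0$. Assume that
\[
\delta:=e^{d/20}\sum_{k\in R}e^{-w(k)/20}<1 .
\]
Then there is a weight $w_+$ such that
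\[
w_+\le w\ \text{ on }\Z^n,\qquad w_+\le w-d\ \text{ on }R,\qquad Z(w_+)\le\frac{Z(w)}{1-\delta}.
\]
\end{lemma}

\begin{proof}
Since $\delta<1$, we have $w>d$ on $R$. Define
\[
w_+(k)=\inf\Big\{w(k_0)+\sum_{i=1}^p(w(k_i)-d)\Big\},
\]
where the infimum is over all $p\ge0$ and all decompositions $k=k_0+k_1+\dots+k_p$ with $k_0\in\Z^n$ and $k_1,\dots,k_p\in R$. This function is non-negative and even, and it vanishes at $0$. It is subadditive, as one sees by concatenating two decompositions and adding their first terms. The decompositions $k=k$ and $k=0+k$ give the first two inequalities.

Finally, $e^{-w_+(k)/20}$ is a supremum over the decompositions of $k$. Bounding it by the corresponding sum, and summing over $k$, we get $Z(w_+)\le Z(w)\sum_{p\ge0}\delta^p$.
\end{proof}

\begin{remark}
If $w$ is the support function of $\mathcal C$, the lemma corresponds to removing from $\mathcal C$ the caps $\{y:k\cdot y>w(k)-d\}$, $k\in R$. No depth is paid in $Z$ for a single step, however large $d$ is, as long as the total mass $\delta$ is small.
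\end{remark}

For a cube $B$, a weight $w$ and $r,\sigma>0$ we set
\[
\|g\|_{B,r,\sigma,w}=\sum_ke^{w(k)+\sigma|k|}\sup_{B_r}|g_k|,\qquad\mathcal U(B,r,\sigma)=\{|\operatorname{Im}\theta|_\infty<\sigma\}\times B_r .
\]
The norm bounds the supremum of $|g|$ on $\mathcal U(B,r,\sigma)$. All the Cauchy estimates below are taken on polydiscs, so their constants do not depend on $n$.

\begin{lemma}\label{brackets}
For $0<\rho<r$, $0<s<\sigma$ and $j\ge1$ one has
\[
\frac1{j!}\|\ad_\chi^jg\|_{B,r-\rho,\sigma-s,w}\le\Big(\frac{8\|\chi\|_{B,r,\sigma,w}}{\rho s}\Big)^j\|g\|_{B,r,\sigma,w}.
\]
\end{lemma}

\begin{proof}
Write $\|\cdot\|_u$ for the norm with parameters $r-u\rho$ and $\sigma-us$. We have
\[
\{g_ke^{ik\cdot\theta},\chi_le^{il\cdot\theta}\}=i\,(g_k\,k\cdot\nabla\chi_l-\chi_l\,l\cdot\nabla g_k)\,e^{i(k+l)\cdot\theta}.
\]
We use the subadditivity of $w$, the Cauchy estimates and the inequality $xe^{-tx}\le1/(et)$. For $\frac12\le u<v\le1$ they give
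\[
\|\{g,\chi\}\|_v\le\frac{2}{e\,v(v-u)\rho s}\|g\|_u\|\chi\|_0\le\frac{4}{e(v-u)\rho s}\|g\|_u\|\chi\|_0 .
\]
Apply this $j$ times with $v-u=1/(2j)$, and use $(j/e)^j\le j!$.
\end{proof}

From now on $H,h,Q,K,w,\e$ are as in Theorem \ref{thmkam}. Set
\[
\ell_0=\e^{1/8},\qquad\ell_{m+1}=\ell_m^{3/2},\qquad\sigma_m=1+2^{-m}.
\]
We may assume that $nK^2Z(w)\ell_0^{1/4}$ is smaller than any given absolute constant, since otherwise the theorem is trivial for $C_0$ large. In particular $\sum_m4^m\ell_m^{1/4}\le2\ell_0^{1/4}$. We use this smallness without further mention.

\begin{definition}\label{cell}
A \emph{cell of generation $m$} is a cube $B\subset Q$ with side in $[\ell_m/4,\ell_m]$, together with a weight $w_B$ and a real analytic symplectic map $\Psi_B$. The map is defined on $\mathcal U_B=\mathcal U(B,\ell_m,\sigma_m)$ and is injective on real points. We require $H\circ\Psi_B=h_B(I)+f_B(\theta,I)$, with $h_B,f_B$ real analytic, and
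\begin{gather*}
\|f_B\|_{B,\ell_m,\sigma_m,w_B}\le\ell_m^8,\qquad\sup_{B_{\ell_m}}|\partial^2(h_B-h)|_\infty\le\sum_{i<m}\ell_i^5,\\
Z(w_B)\le Z(w)\prod_{i<m}(1-2^{-i-2})^{-1}.
\end{gather*}
\end{definition}

For every cell we thus have $Z(w_B)\le2Z(w)$, and $|\partial^2h_B|_\infty\le2K$ on $B_{\ell_m}$. The iterative step is the following.

\begin{proposition}\label{step}
Every cell $B$ of generation $m$ contains finitely many cells $B'$ of generation $m+1$, with $\Psi_{B'}=\Psi_B\circ\Phi_{B'}$, such that the following holds.
\begin{enumerate}
\item The sets $\Phi_{B'}(\T^n\times B')$ are pairwise disjoint and contained in $\T^n\times B$. With an absolute constant $C$,
\[
\sum_{B'}|B'|\ge\big(1-C\,2^mnK^2Z(w)\,\ell_m^{1/4}\big)|B| .
\]
\item $\Phi_{B'}$ maps $\mathcal U_{B'}$ into $\mathcal U_B$, with $|\Phi_{B'}-\mathrm{id}|_\infty\le2\ell_m^5$ and $|D\Phi_{B'}-\Id|_\infty\le\ell_m^3$.
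\item $|\nabla h_{B'}-\nabla h_B|_\infty\le2\ell_m^7$ on $B'$.
\item $w_{B'}\le w_B$. If $k\neq0$ and $|k\cdot\nabla h_B(I)|\le\ell_{m+1}|k|$ for some $I\in B'$, then $w_{B'}(k)\le w_B(k)-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\ell=\ell_m$, $\ell_+=\ell^{3/2}$ and $\gamma=12K\ell_+$. Divide $B$ into congruent cubes $V$ with side in $[\ell_+/2,\ell_+]$. Let $c_V$ be the centre of $V$, and define
\[
R_V=\{k\neq0\,:\,|k\cdot\nabla h_B(c_V)|<\gamma|k|\}.
\]
On $V_{2\ell_+}\subset B_\ell$ we have
\begin{equation}\label{variation}
|\nabla h_B(I)-\nabla h_B(c_V)|_\infty\le5K\ell_+\le\gamma/2 .
\end{equation}

\smallskip\noindent\emph{Choice of the cubes and of the weights.}
Fix $k\ne0$ and let $c$ be the centre of $B$. By the Schwarz lemma and Definition \ref{cell}, for $I\in B$,
\[
|\partial^2h_B(I)-\partial^2h(c)|_\infty\le K\ell+2\ell_0^5\le\frac1{2K}.
\]
On the other hand $|\partial^2h(c)k|_\infty\ge|k|_\infty/K$. So there is an index $j$ such that, everywhere on $B$,
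\[
|\partial_{I_j}(k\cdot\nabla h_B)|\ge\frac{|k|_\infty}{2K}\ge\frac{|k|}{2nK}.
\]
If $k\in R_V$, then $|k\cdot\nabla h_B|<2\gamma|k|$ on $V$, by \eqref{variation}. On each segment of $B$ parallel to the $j$-th axis, this inequality holds on a set of length at most $8nK\gamma$. Hence the proportion of cubes $V$ with $k\in R_V$ is at most
\begin{equation}\label{proportion}
\frac{8nK\gamma}{\ell/4}=384\,nK^2\ell^{1/2}.
\end{equation}

Now take $d=5\log(1/\ell)$ and let
\[
\delta_V=e^{d/20}\sum_{k\in R_V}e^{-w_B(k)/20}=\ell^{-1/4}\sum_{k\in R_V}e^{-w_B(k)/20}.
\]
The weight $w_B$ is the same for all the cubes $V$. So, by \eqref{proportion}, the average of $\delta_V$ over $V$ is at most $768\,nK^2Z(w)\ell^{1/4}$. We discard the cubes with $\delta_V>2^{-m-2}$. By Markov's inequality their proportion is at most $C2^mnK^2Z(w)\ell^{1/4}$.

For each remaining $V$, let $B'$ be the concentric cube whose side is shorter by $\ell^4$. This side is at least $\ell_+/4$, and $|B'|\ge(1-2n\ell^{5/2})|V|$. The measure estimate in item 1 follows. Let $w_{B'}$ be the weight given by Lemma \ref{cut} for $w_B$, $R_V$ and $d$. It satisfies the bound on $Z$ in Definition \ref{cell}. A vector $k$ as in item 4 belongs to $R_V$, by \eqref{variation}, so item 4 holds.

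\smallskip\noindent\emph{The change of variables.}
Write $f_B=f_{B,0}+f^{\rm res}+F$, where $f_{B,0}$ is the average, $f^{\rm res}$ collects the harmonics in $R_V$, and $F$ collects the others. Define
\[
\chi=\sum_{k\notin R_V\cup\{0\}}\frac{f_{B,k}(I)}{i\,k\cdot\nabla h_B(I)}\,e^{ik\cdot\theta}.
\]
This function is real analytic and $\{h_B,\chi\}=-F$. By \eqref{variation}, the divisors have modulus at least $\gamma/2$ on $V_{2\ell_+}$. Hence
\[
\|\chi\|_{V,2\ell_+,\sigma_m,w_B}\le2\ell^8/\gamma\le\ell^{13/2}.
\]

Let $s=2^{-m-1}=\sigma_m-\sigma_{m+1}$, and note that $\ell_+\le s$. By the Cauchy estimates, the Hamiltonian vector field of $\chi$ is bounded by $2\ell^5$ on $\mathcal U(V,\frac32\ell_+,\sigma_m-\frac12s)$. So its flow is defined on $\mathcal U(V,\frac54\ell_+,\sigma_m-\frac34s)$ for complex times $|t|\le1$, and it moves points by at most $2\ell^5$.

Let $\Phi_{B'}$ be the time-one map. A further Cauchy estimate gives $|D\Phi_{B'}-\Id|_\infty\le8\ell^{7/2}\le\ell^3$ on $\mathcal U_{B'}$, which proves item 2. Since $2\ell^5<\ell^4/2$, the image of $\T^n\times B'$ lies in the interior of $\T^n\times V$. This completes the proof of item 1.

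\smallskip\noindent\emph{The new Hamiltonian.}
By \eqref{lie} we have $(h_B+f_B)\circ\Phi_{B'}=h_{B'}+f_{B'}$, with
\[
h_{B'}=h_B+f_{B,0},\qquad f_{B'}=f^{\rm res}+\mathcal E,\qquad\mathcal E=\sum_{j\ge1}\frac1{j!}\ad_\chi^j\Big(f_B-\frac F{j+1}\Big).
\]
Since $|f_{B,0}|\le\ell^8$ on $B_\ell$, on $B_{\ell/2}$ we have $|\nabla f_{B,0}|_\infty\le2\ell^7$ and $|\partial^2f_{B,0}|_\infty\le16\ell^6\le\ell^5$. This gives item 3 and the bound on $h_{B'}$ in Definition \ref{cell}.

We apply Lemma \ref{brackets} with $\rho=\ell_+$. The ratio of the resulting geometric series is at most $2^{m+4}\ell^5\le\frac12$. As $w_{B'}\le w_B$, we obtain
\[
\|\mathcal E\|_{B',\ell_+,\sigma_{m+1},w_{B'}}\le2^{m+5}\ell^{13}.
\]
As $w_{B'}\le w_B-d$ on $R_V$, we also have
\[
\|f^{\rm res}\|_{B',\ell_+,\sigma_{m+1},w_{B'}}\le e^{-d}\ell^8=\ell^{13}.
\]
The sum of these two bounds is at most $\ell^{12}=\ell_+^8$. So $B'$ is a cell of generation $m+1$.
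\end{proof}

\begin{proof}[Proof of Theorem \ref{thmkam}]
Divide $Q$ into congruent cubes with side in $[\ell_0/2,\ell_0]$. With $\Psi_B=\mathrm{id}$, $h_B=h$ and $w_B=w$, they are cells of generation $0$. We apply Proposition \ref{step} repeatedly.

Let $\mathcal K_m$ be the union of the sets $\Psi_B(\T^n\times B)$ over the cells of generation $m$. The $\mathcal K_m$ are compact and decreasing. The maps $\Psi_B$ preserve volume, and the sets forming $\mathcal K_m$ are disjoint for $m\ge1$. By item 1, the complement of $\mathcal K=\bigcap_m\mathcal K_m$ has relative measure at most
\[
CnK^2Z(w)\sum_m2^m\ell_m^{1/4}\le2CnK^2Z(w)\,\e^{1/32}.
\]

It remains to show that each $x\in\mathcal K$ lies on a KAM torus contained in $\mathcal K$. Each generation is finite, so there is a chain of cells $B^0\supset B^1\supset\cdots$, each obtained from the previous one, with $x\in\Psi_m(\T^n\times B^m)$ for all $m$. Here $\Psi_m,h_m,f_m,w_m$ denote the data of $B^m$. Let $I_*$ be the common point of these cubes.

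By item 2, $|D\Psi_m-\Id|_\infty\le\frac12$ on the convex domain $\mathcal U_{B^m}$, and $|\Psi_{m+1}-\Psi_m|_\infty\le4\ell_m^5$ on $\mathcal U_{B^{m+1}}$. Hence $\Psi_m(\cdot,I_*)$ converges uniformly on $\{|\operatorname{Im}\theta|_\infty<1\}$ to an analytic map $U$, and
\[
|U(\theta)-(\theta,I_*)|_\infty\le4\ell_0^5\le\tfrac12\e^{1/2}.
\]
The derivative of the angular component of $U$ is within $\frac12$ of the identity. So $U(\T^n)$ is an analytic graph, and it is Lagrangian, being a $C^1$ limit of Lagrangian tori. It lies in every $\mathcal K_m$, because these sets are closed and decreasing. It contains $x$, because $x=\Psi_m(\theta_m,I_m)$ with $|I_m-I_*|_\infty\le\ell_m$.

By item 3, $\nabla h_m(I_*)$ converges to a vector $\omega$, and $|\nabla h_m(I_*)-\omega|_\infty\le\ell_{m+1}$. The first derivatives of $f_m$ are bounded by $\ell_m^7$ on $\T^n\times\{I_*\}$. Passing to the limit in the identity $X_H\circ\Psi_m=D\Psi_m\,X_{h_m+f_m}$ between Hamiltonian vector fields, we find $X_H\circ U=DU\,\omega$. So the torus is invariant and carries the linear flow of frequency $\omega$.

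Finally, suppose that $k\cdot\omega=0$ for some $k\ne0$. Then item 4 gives $w_{m+1}(k)\le w_m(k)-1$ for every $m$. This is impossible, since weights are non-negative.
\end{proof}

\appendix
\section{On small sums of roots of unity}\label{app}

Here we prove the arithmetic statement used in Section \ref{chain}.

\begin{proposition}\label{roots}
For every $s\ge1$ there is $\lambda_s$ such that the following set has natural density zero: the integers $L$ for which some sum of at most $s$ $L$-th roots of unity has modulus in $(0,L^{-\lambda_s})$.
\end{proposition}

For prime orders this kind of statement is due to Habegger \cite{Ha}, with a stronger bound on the number of exceptions. We adapt his approach to all orders, starting from his counting theorem. For $X\subset\R^n$, let $X^{\rm alg}$ be the union of the connected semialgebraic subsets of $X$ of positive dimension.

\begin{theorem}[{\cite[Theorem 2]{Ha}}, for rational points]\label{hab}
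Let $X\subset\R^n$ be closed and definable in a polynomially bounded o-minimal structure, and let $\nu>0$. There are $c\ge1$ and $\vartheta\in(0,1]$ such that the following holds for all $\lambda\ge1/\vartheta$ and $\tau\ge1$. The number of points $q\in\mathbb Q^n$ whose coordinates have height at most $\tau$, and which satisfy
\[
\operatorname{dist}(q,X)<\tau^{-\lambda},\qquad\operatorname{dist}(q,X^{\rm alg})\ge\tau^{-\vartheta\lambda},
\]
is at most $c\,\tau^\nu$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{roots}]
We prove by induction on $s$ that there are $\lambda_s\ge1$ and a set $\mathcal A_s\subset\N$, with $\sum_{m\in\mathcal A_s}1/m<\infty$, such that:
\begin{itemize}
\item[$(*)$] for every $m_0$, every sufficiently large $L$ in the set of the statement has a divisor $m\ge m_0$ belonging to $\mathcal A_s$.
\end{itemize}
This is enough, because the upper density of that set is then at most $\sum_{m\in\mathcal A_s,\,m\ge m_0}1/m$ for every $m_0$. For $s=1$ the set is empty.

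Let $s\ge2$, and consider
\[
\Sigma(x)=1+\sum_{j=1}^{s-1}e^{2\pi ix_j},\qquad X=\{x\in[0,1]^{s-1}:\Sigma(x)=0\}.
\]
The set $X$ is compact, non-empty and definable in the polynomially bounded structure $\R_{\rm an}$. By the \L ojasiewicz inequality, $\operatorname{dist}(x,X)\le C|\Sigma(x)|^b$ on $[0,1]^{s-1}$ for some $b>0$.

At each point of $X^{\rm alg}$ some proper non-empty subsum of $\Sigma$ vanishes. Indeed, such a point lies in the closure of a non-constant analytic semialgebraic arc contained in $X$. Exponentials of algebraic functions whose pairwise differences are non-constant are linearly independent over $\C$; this is a special case of Ax's theorem \cite{Ax}. So the terms of $\Sigma$ that are constant along the arc add up to zero. They include the term $1$, and they are not all the terms.

Apply Theorem \ref{hab} with $\nu=\frac12$ and $\lambda=(\lambda_{s-1}+1)/\vartheta$, and let $\mathcal Q_\tau$ be the set counted there. Let $m(q)$ denote the least common denominator of the coordinates of $q$. Define
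\[
\mathcal A_s=\mathcal A_{s-1}\cup\bigcup_{\tau=1,2,4,\dots}\{m(q)\,:\,q\in\mathcal Q_\tau,\ m(q)>\tau/2\}.
\]
Since $\#\mathcal Q_\tau\le c\sqrt\tau$, the sum of the reciprocals converges. Choose $\lambda_s\ge\lambda_{s-1}+1$ with $b\lambda_s\ge\lambda+1$.

Sums with fewer than $s$ terms are covered by the induction hypothesis. Dividing a sum of $s$ terms by its first term, we may assume that $0<|\Sigma(q)|<L^{-\lambda_s}$, where $q\in[0,1)^{s-1}$ is rational and $m=m(q)$ divides $L$. There are finitely many $q$ with a given denominator, so $m\to\infty$ as $L\to\infty$. We distinguish two cases.

Suppose that some proper non-empty subsum of $\Sigma(q)$ has modulus less than $\frac12m^{-\lambda_{s-1}}$. Then this subsum and the complementary one both have modulus less than $m^{-\lambda_{s-1}}$, and one of them is nonzero. The induction hypothesis, applied to $m$, provides the divisor required in $(*)$.

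Otherwise, let $\tau$ be the power of $2$ with $\tau/2<m\le\tau$. For $m$ large, the description of $X^{\rm alg}$ gives $\operatorname{dist}(q,X^{\rm alg})\ge\tau^{-\lambda_{s-1}-1}=\tau^{-\vartheta\lambda}$. Moreover $\operatorname{dist}(q,X)\le Cm^{-\lambda-1}<\tau^{-\lambda}$. Thus $q\in\mathcal Q_\tau$, and $m$ itself belongs to $\mathcal A_s$.
\end{proof}

\end{document}
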